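# The total rank conjecture for all Noetherian rings: equality and sharpness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Avramov's Total Rank Conjecture over every commutative Noetherian ring: a finite projective resolution of a nonzero module of codimension $c$ has total rank at least $2^c$. Over any local ring, equality holds only for quotients by regular sequences. We also show that excluding these quotients does not improve the bound by any constant factor, which answers a question of Charalambous, Evans and Miller in the negative.

## 1. Introduction

Rings are commutative and local rings are Noetherian. We write $\beta(M)=\sum_i\beta_i(M)$ for the total Betti number of a module, and $\operatorname{rank}F=\sum_i\operatorname{rank}F_i$ for a complex. A *short complex* over a local ring of dimension $d$ is a complex $0\to F_d\to\dots\to F_0\to0$ of finite free modules whose homology is nonzero and of finite length. (These are called *tiny* in [VW].)

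### Previous results

The Total Rank Conjecture predicts that $\operatorname{rank}P\ge2^c$ for every finite projective resolution $P$ of a nonzero module $M$, where $c=\operatorname{ht}\operatorname{ann}M$.

* Walker [Wa] proved it when $R$ is locally a complete intersection and $M$ is $2$-torsion free, and when $R$ has odd prime characteristic. Over quasi-Roberts local rings (for example, complete intersections) in which $2$ is invertible, he proved the bound for modules of finite length and characterized equality.
* VandeBogert and Walker [VW] proved it for all rings containing a field, for short complexes as well as modules. They characterized equality over Cohen–Macaulay quasi-Roberts rings of characteristic $2$. In mixed characteristic $(0,2)$ they obtained the bound $2^{d-1}$. Their *Extended Total Rank Conjecture* predicts that every short complex has rank at least $2^d$, with equality only for Koszul complexes.
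* VandeBogert [V] proved the bound for free complexes of any length over regular rings of characteristic $2$. That statement fails in residue characteristic other than $2$, by examples of Iyengar and Walker [IW].

To my knowledge, the conjecture has remained open in mixed characteristic, even over $\mathbb Z_2[[x_2,\dots,x_d]]$. The equality case over general Cohen–Macaulay rings has remained open in every characteristic.

Charalambous, Evans and Miller [CEM] asked whether $\beta(M)\ge2^c+2^{c-1}$ whenever $M$ is not a complete intersection; see the survey [BG]. This holds, for instance, for monomial ideals [BSe] and for graded modules of low regularity [BW].

### New results

**Theorem A.** *Let $R$ be a Noetherian ring with connected spectrum. Let $M\ne0$ be a module with a finite resolution $P$ by finitely generated projective modules, and let $c=\operatorname{ht}\operatorname{ann}M$. Then $\operatorname{rank}P\ge2^c$. If $R$ is local and equality holds, then $M\cong R/(y_1,\dots,y_c)$ for a regular sequence $y_1,\dots,y_c$.*

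This removes the extra hypotheses from both assertions of Walker's theorem. It follows from the next result.

**Theorem B.** *Let $R$ be any local ring of dimension $d$.*

1. *Every short complex $F$ has $\operatorname{rank}F\ge2^d$.*
2. *If equality holds, then $\operatorname{rank}F_i=\binom di$ for all $i$, and $H_0(F)$ is the quotient of $R$ by a system of parameters.*
3. *If $R$ is Cohen–Macaulay, every short complex of rank $2^d$ is isomorphic to the Koszul complex on a system of parameters. If $d\ge3$ and $R$ is not Cohen–Macaulay, some short complex of rank $2^d$ is not isomorphic to a Koszul complex.*

Thus in dimension at least $3$, the Extended Total Rank Conjecture holds for $R$ if and only if $R$ is Cohen–Macaulay.

**Theorem C.** *Let $k$ be a field, $n\ge2$ and $c=2n+1$. In $P=k[a_1,b_1,\dots,a_n,b_n,z]$ put $\sigma=\prod_ia_ib_i$ and*
$$I=(z^2)+(a_i^2,\ b_i^2,\ zb_i,\ za_i-\sigma/b_i\ :\ 1\le i\le n).$$
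*Then $I$ has height $c$ and is not a complete intersection.*

1. *If $\operatorname{char}k=0$ or $\operatorname{char}k>n$, then*
$$\beta(P/I)\le2^c+4\binom cn=2^c\bigl(1+O(c^{-1/2})\bigr).$$
*In particular, $\beta(P/I)<2^c+2^{c-1}$ for $n\ge20$.*
2. *If $\operatorname{char}k=p>0$, then $\limsup_{n}\beta(P/I)/2^c\le1+2/p$.*

So the Charalambous–Evans–Miller question has a negative answer over every field of characteristic other than $2$ and $3$. Moreover, there is no constant $\gamma>1$ such that $\beta(M)\ge\gamma\,2^c$ for all modules that are not complete intersections. We do not settle the Buchsbaum–Eisenbud–Horrocks conjecture on individual Betti numbers.

### Methods and credit

We follow Walker's strategy of bounding the homology of $F\otimes F$ from below using the second Adams operation. In place of ordinary length we use Faltings' normalized length on a perfectoid algebra, as developed by Cai, Lee, Ma, Schwede and Tucker [CLMST]. The use of descent in rational $K$-theory to control the resulting Euler characteristic appears in OpenAI's proof of Serre positivity [O1]; see also [Ma, §2]. The argument of Lemma 2.3 appears in [O2, §2]. I claim no novelty for the tools in Sections 2 and 3, but I prove them in the form needed here.

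There are three new steps:

* a comparison of symmetric and divided squares that works in every characteristic, modelled on the long exact sequence argument of [VW] (Section 4);
* a proof that equality makes $F$ linear over a fibre cone (Section 5);
* a realization of the Iyengar–Walker Lefschetz construction as the cone of a map from a complete intersection to a module (Section 7).

## 2. Reductions and normalized length

### Reductions

Theorem B is trivial for $d=0$. A short complex is the direct sum of a minimal short complex and a contractible complex. Hence parts (1) and (2) follow from this numerical statement.

**(∗)** *If $F$ is a minimal short complex over a local ring of dimension $d\ge1$, then $\operatorname{rank}F\ge2^d$, and equality implies $\operatorname{rank}F_i=\binom di$ for all $i$.*

Suppose first that $R\supseteq\mathbb Q$. Choose a system of parameters $x_1,\dots,x_d$ acting null-homotopically on $F$. We then have finitely many polynomial equations over $\mathbb Z$:
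$$\partial^2=0,\qquad\partial h_j+h_j\partial=x_j\cdot\mathrm{id},\qquad a^N=\textstyle\sum_jc_{a,j}x_j\ \text{ for each entry $a$ of }\partial .$$
Hochster's theorem [BH, Theorem 8.4.1] says that such a system also has a solution in a local ring of prime characteristic, with the $x_j$ again a system of parameters. This solution is a minimal short complex with the same ranks. So we may assume that the residue field has characteristic $p>0$.

Minimal short complexes are preserved by base change along local maps between $d$-dimensional rings with Artinian closed fibre. We may therefore assume that $R$ is a complete domain with algebraically closed residue field $k$.

By Cohen's theorem, or the Cohen–Gabber theorem [KS] in characteristic $p$, the ring $R$ is finite and generically separable over a subring
$$A=W(k)[[x_2,\dots,x_d]]\ \ (\text{with }x_1=p)\qquad\text{or}\qquad A=k[[x_1,\dots,x_d]].$$
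Let $S$ be the integral closure of $A$ in a Galois closure of $\operatorname{Frac}R$ over $\operatorname{Frac}A$, and let $G$ be the Galois group. Then $(S,\mathfrak m,k)$ is a complete local domain, finite over $R$, and $S^G=A$. **It suffices to prove (∗) over $S$.**

Write $x=x_1,\dots,x_d$ and $x^t=x_1^t,\dots,x_d^t$. Koszul complexes and their homology are denoted $K(x;-)$ and $H_i(x;-)$.

### Normalized length

Let $A_e=A[x_1^{1/p^e},\dots,x_d^{1/p^e}]$. This is a regular local ring whose maximal ideal $\mathfrak m_e$ is generated by the $x_i^{1/p^e}$. Let $A_\infty$ be the $p$-adic completion of $\bigcup_eA_e$; in characteristic $p$ it is just the union. It is a perfectoid ring.

Call an $A_\infty$-module *torsion* if it is killed by a power of $(x)$. Normalized length [CLMST, §2.2] assigns to each torsion module $N$ a number $\lambda(N)\in[0,\infty]$, with these properties:

* $\lambda$ is additive on short exact sequences;
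* $\lambda(N)$ is the supremum of $\lambda(N')$ over finitely generated submodules $N'\subseteq N$;
* $\lambda(N_e\otimes_{A_e}A_\infty)=p^{-ed}\operatorname{length}(N_e)$ for an $A_e$-module $N_e$ of finite length.

Call $N$ *null* if $\lambda(N)=0$. Null modules are closed under subquotients and extensions.

The valuations $p^{-e}\operatorname{ord}_{\mathfrak m_e}$ on the rings $A_e$ are compatible. They extend by continuity to a valuation $v:A_\infty\to[0,\infty]$. Call an ideal $\mathfrak b\subseteq A_\infty$ *large* if $\inf v(\mathfrak b)=0$. Products of large ideals are large.

**Lemma 2.1.**

(a) *If $v(h)<\infty$, then $\lambda(A_\infty/(x^t,h))\le v(h)\,t^{d-1}$.*

(b) *A torsion module is null if and only if each of its elements has large annihilator.*

*Proof.* (a) After changing $h$ modulo a high power of $p$, we may assume $h\in A_e$. Put $q=p^e$. The initial form of $h$ in $\operatorname{gr}A_e=k[Y_1,\dots,Y_d]$ has degree $qv(h)$. Let $Y^\alpha$ be its leading monomial for some monomial order. Then
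$$\operatorname{length}A_e/(x^t,h)\le\dim_kk[Y]/(Y_1^{tq},\dots,Y_d^{tq},Y^\alpha)\le qv(h)\,(tq)^{d-1}.$$
Now divide by $q^d$.

(b) It suffices to treat a cyclic module $A_\infty/\mathfrak b$. If $\mathfrak b$ is large, apply (a). Otherwise choose $e$ with $d/p^e\le\min(1,\inf v(\mathfrak b))$. For $e'\ge e$ we have $\mathfrak m_{e'}^{dp^{e'-e}}\subseteq\mathfrak m_eA_{e'}$. Approximating elements of $\mathfrak b$ modulo $p$ therefore gives $\mathfrak b\subseteq\mathfrak m_eA_\infty$. Hence $\lambda(A_\infty/\mathfrak b)\ge p^{-ed}>0$. ∎

### The algebra $B$

Choose $0\ne g\in A$ such that $A[1/g]\to S[1/g]$ is a $G$-Galois cover. Put
$$B=(S\otimes_AA_\infty)_{\mathrm{perfd}},\qquad\mathfrak a=\ker\bigl(A_\infty\to(A_\infty/g)_{\mathrm{perfd}}\bigr).$$
In characteristic $p$, $B$ is the perfection of $S$. The group $G$ acts $A_\infty$-linearly on $B$, compatibly with its action on $S$.

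The ideal $\mathfrak a$ contains $g$ and is idempotent modulo every $p^N$ [BS, §10.1]. Thus $v_0=\inf v(\mathfrak a)$ is finite and satisfies $v_0\ge\min(2v_0,N)$ for all $N$. So $\mathfrak a$ is large.

The almost purity theorem of Bhatt and Scholze [BS, Theorem 10.9] gives the following.

* **(P1)** $B$ is a perfectoid ring, hence reduced, and $B/p$ is $\mathfrak a$-almost finite projective over $A_\infty/p$. In particular, $\mathfrak a$ kills $\operatorname{Tor}_i^{A_\infty/p}(-,B/p)$ for $i>0$.
* **(P2)** The cohomology of the cone of $A_\infty\to R\Gamma(G,B)$ is killed by $\mathfrak a$.

**Lemma 2.2** (cf. [CLMST, §4])**.**

(a) *$\operatorname{Tor}_i^A(N,B)$ is null for all $i>0$ and all $A$-modules $N$ of finite length.*

(b) *$\lambda(B/xB)<\infty$ and $\lambda(B/\mathfrak mB)>0$.*

*Proof.* (a) We may take $N=k$, so the modules in question are the $H_i(x;B)$. In characteristic $p$ they are killed by $\mathfrak a$, by (P1).

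In mixed characteristic, put $x'=x_2,\dots,x_d$ and let $B[p]$ be the kernel of $p$ on $B$. There are exact sequences
$$H_{i-1}(x';B[p])\to H_i(x;B)\to H_i(x';B/p).$$
For $i>0$ the right term is killed by $\mathfrak a$. Since $B$ is reduced, the left term is killed by every $p^{1/p^e}$. Both are null by Lemma 2.1.

(b) *Positivity.* Suppose $B/\mathfrak mB$ is null. Then so is $B/xB$, which has a finite filtration by quotients of $B/\mathfrak mB$. By (a), every $H_i(x;B)$ is then null, and hence so is every cohomology module of $R\Gamma(G,K(x;B))$. By (P2), $A_\infty/(x)$ is null. This is a contradiction, since its normalized length is $1$.

*Finiteness.* By the Galois property, there are $s_j,t_j\in S$ $(1\le j\le r)$ and $m\ge0$ such that $\sum_js_j\tau(t_j)$ equals $g^m$ for $\tau=1$ and $0$ for all other $\tau\in G$. For $b\in B$ this gives
$$g^mb=\sum_js_j\sum_{\tau\in G}\tau(t_jb).$$
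By (P2), $gB^G$ lies in the image of $A_\infty$. So $h=g^{m+1}$ satisfies $hB\subseteq\sum_jA_\infty s_j$.

Fix $b_1,\dots,b_n\in B$, and let $N_t$ be the $A_\infty$-submodule they generate in $B/x^tB$. Considering $hN_t$ and $N_t/hN_t$ gives
$$\lambda(N_t)\le rt^d+n\,v(h)\,t^{d-1}.$$
Choose a composition series $(x^t)=I_0\subset\dots\subset I_{t^d}=A$, with $I_j=I_{j-1}+A\mu_j$. By (a), multiplication by $\mu_j$ gives a map $B/xB\to I_jB/I_{j-1}B$ with null kernel. The $j$th graded piece of $N_t$ for the induced filtration contains the image of $N_1$. Hence $\lambda(N_t)\ge t^d\lambda(N_1)$.

Letting $t\to\infty$ gives $\lambda(N_1)\le r$. Since the $b_i$ were arbitrary, $\lambda(B/xB)\le r$. ∎

Let $\operatorname{Perf}^{\rm fl}(S)$ be the category of bounded complexes of finite free $S$-modules with finite length homology. For $C$ in this category, a power of $\mathfrak m$ acts null-homotopically on $C$. So we may define
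$$h_i(C)=\lambda\bigl(H_i(C\otimes_SB)\bigr).$$

**Lemma 2.3.** *The numbers $h_i(C)$ are finite. If $H_i(C\otimes_Sk)=0$ for $i>n$, then $h_i(C)=0$ for $i>n-d$.*

*Proof.* We may assume that $C$ is minimal, so $C_i=0$ for $i>n$. Choose $t$ so that each $x_j^t$ is null-homotopic on $C$. Then the shift $C[d]$ is a direct summand of $C\otimes K(x^t;S)$. Hence $H_i(C\otimes B)$ is a summand of $H_{i+d}(C\otimes K(x^t;B))$.

By Lemma 2.2, $H_j(x^t;B)$ is null for $j>0$ and has finite normalized length for $j=0$. So the homology of $C\otimes K(x^t;B)$ has finite normalized length and is null in degrees above $n$. ∎

## 3. The Adams operation

Let $K_0^{\rm fl}(S)$ be the Grothendieck group of $\operatorname{Perf}^{\rm fl}(S)$. It carries the usual Euler characteristic $\chi$, and also the homomorphism
$$\chi_B(C)=\sum_i(-1)^ih_i(C).$$
Both are $G$-invariant. For $\chi_B$, this is because $G$ acts $A_\infty$-linearly on $B$.

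**Proposition 3.1.** *The space $(K_0^{\rm fl}(S)\otimes\mathbb Q)^G$ is spanned by $[K(x;S)]$.*

*Proof.* Let $\mathcal E=KH\otimes\mathbb Q$ be rational homotopy $K$-theory. All schemes below are quasi-projective over $A$. We use two standard facts.

* $\mathcal E$ is insensitive to nilpotents. If $X'\to X$ is proper and is an isomorphism outside a closed subscheme $Z$ with preimage $Z'$, there is a long exact sequence [Ci]
$$\cdots\to\mathcal E_n(X)\to\mathcal E_n(Z)\oplus\mathcal E_n(X')\to\mathcal E_n(Z')\to\cdots.$$
* A finite locally free surjection $f:Y\to X$ has a transfer $f_*$ that is compatible with base change. The composite $f_*f^*$ is multiplication by $[f_*\mathcal O_Y]$, which is a unit in $K_0(X)\otimes\mathbb Q$.

By a *cover* we mean a finite surjection $f:Y\to X$ with an action of $G$ on $Y$ over $X$ that is transitive on geometric fibres. Call the cover *good* if $f^*:\mathcal E_*(X)\to\mathcal E_*(Y)^G$ is bijective. We prove by induction on $\dim X$ that every cover is good, starting from $X=\emptyset$.

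Suppose a cover $Y'\to X'$ maps properly and equivariantly to $Y\to X$. Suppose also that both maps are isomorphisms over $X\setminus Z$, where $Z$ and its preimage in $X'$ have dimension less than $\dim X$. By the long exact sequences, induction and the five lemma, one cover is good if and only if the other is. In particular, we may replace $X$ by its reduced irreducible components, and so assume that $X$ is integral.

*Case 1: $f$ has a section $s$.* Let $H\subseteq G$ be the stabilizer of $s$. The translates of $s$ cover $Y$, and distinct translates are disjoint over a dense open subset of $X$. So $\coprod_{G/H}X\to Y_{\rm red}$ is finite and is an isomorphism over that subset. The cover $\coprod_{G/H}X\to X$ is good, and hence so is $f$.

*Case 2: $f$ is arbitrary.* By Raynaud–Gruson flattening, we may blow up $X$ and replace $Y$ by its strict transform so that $f$ is locally free. Put $u=[f_*\mathcal O_Y]$. The transfer shows that $f^*$ is injective.

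Let $q_1,q_2:Y\times_XY\to Y$ be the projections, with $G$ acting on the second factor. The cover $q_1$ has a section, so it is good by Case 1. For $\alpha\in\mathcal E_n(Y)^G$ we therefore have $q_2^*\alpha=q_1^*\gamma$ for some $\gamma$. Restricting to the diagonal gives $\gamma=\alpha$. Then
$$f^*f_*\alpha=q_{1*}q_2^*\alpha=q_{1*}q_1^*\alpha=f^*(u)\,\alpha .$$
So $\alpha=f^*(u^{-1}f_*\alpha)$, and $f$ is good.

Apply this to $\operatorname{Spec}S\to\operatorname{Spec}A$ and to the map of punctured spectra. For the groups with support in the closed point, we obtain
$$\mathcal E_0(S\text{ on }\mathfrak m)^G\cong\mathcal E_0(A\text{ on }(x))=\mathbb Q\cdot[K(x;A)].$$
The last equality holds by dévissage, since $A$ is regular.

It remains to compare $K$ with $KH$. Let $\Phi$ be the fibre of $K\otimes\mathbb Q\to\mathcal E$. Weibel's isomorphism $NK_*(T)[1/p]\cong NK_*(T[1/p])$ [We], applied to a ring $T$ and its polynomial extensions, gives $\Phi(X)\simeq\Phi(X[1/p])$ for affine $X$. By Zariski descent [TT], this also holds for the punctured spectrum $U$ of $S$.

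Since $U[1/p]=\operatorname{Spec}S[1/p]$, we get $\Phi(\operatorname{Spec}S)\simeq\Phi(U)$. The localization theorem [TT] now gives $\mathcal E_0(S\text{ on }\mathfrak m)=K_0^{\rm fl}(S)\otimes\mathbb Q$. ∎

For a finite free module $P$, let $D^2P\subseteq P\otimes P$ be the submodule of symmetric tensors. Let $\Psi$ be one of the functors $\Lambda^2$, $\operatorname{Sym}^2$, $D^2$, $\otimes^2$. For $F\in\operatorname{Perf}^{\rm fl}(S)$ concentrated in nonnegative degrees, define $L\Psi(F)$ by applying $\Psi$ to the simplicial module corresponding to $F$ and then normalizing.

This construction commutes with base change and preserves homotopy equivalences. It gives an object of $\operatorname{Perf}^{\rm fl}(S)$ concentrated in nonnegative degrees, and $L{\otimes^2}(F)\simeq F\otimes F$; see [VW, §2].

The Adams operation $\psi^2$ of Gillet and Soulé [GS, §4] is an additive endomorphism of $K_0^{\rm fl}(S)$. It commutes with automorphisms of $S$ and satisfies
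$$\psi^2[F]=[F\otimes F]-2[L\Lambda^2F],\qquad\psi^2[K(x;S)]=2^d[K(x;S)].$$

**Corollary 3.2.** *We have $\chi_B\circ\psi^2=2^d\chi_B$. Moreover, $\chi_B=\kappa\chi$ for a constant $\kappa>0$.*

*Proof.* The maps $\chi$, $\chi_B$ and $\chi_B\circ\psi^2$ are $G$-invariant homomorphisms. By averaging over $G$ and Proposition 3.1, each is determined by its value on $K(x;S)$. These values are $e(x;S)>0$, $\lambda(B/xB)>0$ and $2^d\lambda(B/xB)$, respectively. ∎

**Corollary 3.3.** *If $I\subseteq I'$ are $\mathfrak m$-primary ideals of $S$ and $I'B/IB$ is null, then $I'$ is integral over $I$.*

*Proof.* Let $\mathfrak q=(y_1,\dots,y_d)$ be a minimal reduction of $I$. By Lemma 2.3, $H_i(y;B)$ is null for $i>0$. So
$$\lambda(B/\mathfrak qB)=\kappa\chi(K(y;S))=\kappa\,e(I).$$

View $B$ as a module over $\mathbb Z[Y_1,\dots,Y_d]$ via $Y_i\mapsto y_i$. The module $\mathbb Z[Y]/(Y)^n$ has a filtration with $\binom{n+d-1}d$ factors equal to $\mathbb Z$, and $\operatorname{Tor}_i^{\mathbb Z[Y]}(\mathbb Z,B)=H_i(y;B)$. Hence $\lambda(B/\mathfrak q^nB)=\binom{n+d-1}d\kappa\,e(I)$. Since $I^{n+n_0}\subseteq\mathfrak q^n\subseteq I^n$ for a fixed $n_0$,
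$$\lim_{n\to\infty}d!\,\lambda(B/I^nB)/n^d=\kappa\,e(I).$$
The same formula holds for $I'$.

The module $I'^nB/I^nB$ is null: it is filtered by the images of the $I'^jI^{n-j}B$, and each factor is a quotient of a finite sum of copies of $I'B/IB$. Therefore $e(I)=e(I')$. As $S$ is a complete domain, Rees's theorem [HS, Theorem 11.3.1] shows that $I'$ is integral over $I$. ∎

## 4. The inequality

Fix a minimal short complex $F$ over $S$, with differential $\partial$. Put
$$\beta_i=\operatorname{rank}F_i,\qquad\beta=\sum_i\beta_i,\qquad N=H_0(F\otimes_SB),\qquad\ell=\lambda(N).$$

By Lemma 2.3, $h_i(F)=0$ for $i>0$. If $j$ is the least index with $F_j\ne0$, minimality shows that $H_j(F\otimes B)$ surjects onto $B/\mathfrak mB$, so $h_j(F)>0$. Thus $j=0$, and
$$0<\ell=\chi_B(F)<\infty .$$

The cone of $F\otimes B\to N$ has null homology. This remains true after applying $F\otimes_S-$ or $\operatorname{Hom}_S(F,-)$. In particular,
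$$\sum_ih_i(F\otimes F)=\sum_i\lambda\bigl(H_i(F\otimes N)\bigr)=\beta\ell-2\lambda\bigl(\operatorname{im}(\partial\otimes N)\bigr).\tag{4.1}$$

Write $\Lambda$, $\Sigma$, $D$, $T$ for $L\Lambda^2F$, $L\operatorname{Sym}^2F$, $LD^2F$, $L{\otimes^2}F$. The corresponding sequences of functors on free modules give, in any characteristic, exact sequences of complexes
$$0\to\Lambda\to T\to\Sigma\to0,\qquad0\to D\to T\to\Lambda\to0.\tag{4.2}$$
They are split in each degree, so they remain exact after tensoring with $B$.

**Lemma 4.1.** *$h_i(\Sigma)=h_i(D)$ for all $i\ge2$.*

*Proof.* Let $\nu:\operatorname{Sym}^2\to D^2$ be the natural map $ab\mapsto a\otimes b+b\otimes a$. Let $Q\in\operatorname{Perf}^{\rm fl}(S)$ be the cone of $\nu:\Sigma\to D$.

If $p\ne2$, then $\nu$ is an isomorphism and we are done. Suppose $p=2$. On $k$-vector spaces, both the kernel and the cokernel of $\nu$ are naturally isomorphic to the Frobenius twist $V\mapsto V^{(1)}$. They are spanned by the elements $a^2$ and by the classes of the elements $a\otimes a$, respectively. The Frobenius twist is additive, so we get an exact sequence of complexes
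$$0\to(F\otimes k)^{(1)}\to\Sigma\otimes k\to D\otimes k\to(F\otimes k)^{(1)}\to0 .$$
Hence $H_i(Q\otimes k)=0$ for $i>d+1$. Lemma 2.3 gives $h_i(Q)=0$ for $i\ge2$. The long exact sequence of the cone finishes the proof. ∎

**Proposition 4.2.** *$\sum_ih_i(F\otimes F)\ge2^d\ell$.*

*Proof.* Let $\delta_n$ and $\delta_n'$ be the normalized lengths of the images of the connecting maps
$$H_n(\Sigma\otimes B)\to H_{n-1}(\Lambda\otimes B),\qquad H_n(\Lambda\otimes B)\to H_{n-1}(D\otimes B)$$
arising from (4.2). Truncating the two long exact sequences at these images gives
$$\delta_n=\sum_{i\ge n}(-1)^{i-n}\bigl(h_i(\Sigma)-h_i(T)+h_i(\Lambda)\bigr),$$
$$\delta'_n=\sum_{i\ge n}(-1)^{i-n}\bigl(h_i(\Lambda)-h_i(T)+h_i(D)\bigr).$$
By Lemma 4.1, $\delta_n=\delta_n'$ for $n\ge2$. So for $i\ge1$,
$$h_i(\Lambda)\le h_i(T)+\delta_{i+1}=h_i(T)+\delta'_{i+1}\le h_i(T)+h_{i+1}(\Lambda).$$
Summing over odd $i$ and using $h_0(\Lambda)\ge0$ gives $-\chi_B(\Lambda)\le\sum_{i\text{ odd}}h_i(T)$. By Corollary 3.2,
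$$2^d\ell=\chi_B(T)-2\chi_B(\Lambda)\le\chi_B(T)+2\sum_{i\text{ odd}}h_i(T)=\sum_ih_i(T).\qquad∎$$

Combining Proposition 4.2 with (4.1) gives
$$(\beta-2^d)\,\ell\ \ge\ 2\lambda\bigl(\operatorname{im}(\partial\otimes N)\bigr)\ \ge\ 0.\tag{4.3}$$
Since $\ell>0$, this proves the inequality in (∗), and hence Theorem B(1).

## 5. The case of equality

Keep the notation of Section 4 and assume $\beta=2^d$. Put $r=\beta/2$, and regard $\partial$ as a $2r\times2r$ matrix. Write $I_j(\partial)$ for its ideal of $j\times j$ minors, and put
$$J=I_1(\partial)\subseteq\mathfrak m,\qquad I=I_r(\partial)\subseteq J^r.$$
Over the residue field of any prime other than $\mathfrak m$, the complex $F$ is exact, so $\partial$ has rank exactly $r$ there. Thus $I$ and $J$ are $\mathfrak m$-primary. Since $S$ is a domain, we also have $I_{r+1}(\partial)=0$.

**Lemma 5.1.** *$I^2$ is a reduction of $J^{2r}$.*

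*Proof.* Let $a$ be an entry of $\partial$. By (4.3), $\operatorname{im}(\partial\otimes N)$ is null. The module $aN$ lies in a coordinate projection of this image, so $aN$ is null.

The map
$$H_0\operatorname{Hom}_S(F,F\otimes B)\longrightarrow H_0\operatorname{Hom}_S(F,N)=\operatorname{Hom}_S(H_0F,N)\subseteq N^{\beta_0}$$
has null kernel, and it sends the class of $a\cdot\mathrm{id}$ into $(aN)^{\beta_0}$. So this class generates a null $A_\infty$-module. By Lemma 2.1, there are elements $\varepsilon\in A_\infty$ with $v(\varepsilon)$ arbitrarily small such that
$$\varepsilon a\cdot\mathrm{id}=\partial h+h\partial$$
for some matrix $h$ over $B$, depending on $\varepsilon$.

Take determinants and expand the determinant of the sum in complementary minors:
$$(\varepsilon a)^{2r}\in\sum_jI_j(\partial h)\,I_{2r-j}(h\partial)\subseteq\sum_jI_j(\partial)\,I_{2r-j}(\partial)B=I^2B.$$
The last equality holds because only the term $j=r$ can be nonzero.

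Thus $(I^2,a^{2r})B/I^2B$ is killed by a large ideal, so it is null. By Corollary 3.3, $a^{2r}$ is integral over $I^2$. The entries $a$ generate $J$, so $J^{2r}$ is integral over the ideal generated by the $a^{2r}$. Hence it is integral over $I^2$. ∎

*Proof of Theorem B(2).* The fibre cone $\mathcal R=\bigoplus_nJ^n/\mathfrak mJ^n$ is a standard graded $k$-algebra of dimension $d$. Replace each entry of $\partial$ by its class in $\mathcal R_1$. This gives a matrix $\bar\partial$ with $\bar\partial^2=0$, and hence a graded complex
$$L:\quad0\to\mathcal R(-d)^{\beta_d}\to\dots\to\mathcal R(-1)^{\beta_1}\to\mathcal R^{\beta_0}\to0 .$$

The ideal $I_r(\bar\partial)$ is generated by the image of $I$ in $\mathcal R_r$. By Lemma 5.1 it contains $\mathcal R_n$ for all large $n$. So over the residue field of any prime other than $\mathcal R_+$, the matrix $\bar\partial$ has rank at least $r$, and $L$ is exact there. Hence $L$ has finite length homology.

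We finish with the Herzog–Kühl argument. Let $H_{\mathcal R}(t)$ be the Hilbert series of $\mathcal R$. Then $H_{\mathcal R}(t)\sum_i\beta_i(-t)^i$ is a polynomial, while $H_{\mathcal R}$ has a pole of order $d$ at $t=1$. So $(1-t)^d$ divides $\sum_i\beta_i(-t)^i$, a polynomial of degree at most $d$. Thus $\beta_i=\beta_0\binom di$, and $\beta=2^d$ forces $\beta_0=1$. This completes the proof of (∗).

Now let $F$ be a short complex of rank $2^d$ over an arbitrary local ring $R$. It is minimal by part (1), so $F_0=R$ and $F_1=R^d$ by (∗). Therefore $H_0(F)$ is a quotient of $R$ of finite length by $d$ elements of the maximal ideal. ∎

*Proof of Theorem A.* Let $\mathfrak p$ be any minimal prime of $\operatorname{ann}M$. By the Auslander–Buchsbaum formula, the minimal resolution of $M_{\mathfrak p}$ is a short complex over $R_{\mathfrak p}$. So
$$\operatorname{rank}P\ge\beta(M_{\mathfrak p})\ge2^{\operatorname{ht}\mathfrak p}\ge2^c .$$

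Suppose $R$ is local and $\operatorname{rank}P=2^c$. Then every such $\mathfrak p$ has height $c$, and $P_{\mathfrak p}$ is minimal. By Theorem B(2), $\operatorname{rank}P_i=\binom ci$. Hence $M\cong R/(y_1,\dots,y_c)$ for some elements $y_i$, and $\operatorname{pd}M_{\mathfrak p}=c$.

Every prime $\mathfrak q\supseteq(y)$ contains such a $\mathfrak p$, so $\operatorname{depth}R_{\mathfrak q}\ge\operatorname{pd}M_{\mathfrak q}\ge c$. Thus $(y)$ has grade $c$, and $y_1,\dots,y_c$ is a regular sequence. ∎

## 6. Proof of Theorem B(3)

If $R$ is Cohen–Macaulay, a short complex is acyclic by the acyclicity lemma. If it has rank $2^d$, then by part (2) it is the minimal resolution of the quotient by a system of parameters. So it is a Koszul complex.

Now let $(R,\mathfrak m)$ have dimension $d\ge3$ and depth $t<d$. Choose a regular sequence $x_1,\dots,x_t$ and an element $s$ representing a nonzero socle element of $R/(x_1,\dots,x_t)$. Choose $n$ with $s\notin(x_1,\dots,x_t)+\mathfrak m^n$. Extend the sequence by elements of $\mathfrak m^n$ to a system of parameters $x_1,\dots,x_{d-1},y$, and put $x_d=y^2$. Then $s\notin(x)=(x_1,\dots,x_d)$.

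Let $(K,\partial)$ be the Koszul complex on $x$, with exterior generators $e_i$ and contraction operators $\iota_i$. Write $sy=\sum_{i\le t}c_ix_i$. Then
$$z=se_d-y\sum_{i\le t}c_ie_i$$
is a cycle. Since $d\ge3$, the coefficients $z_1,z_2$ of $e_1,e_2$ in $z$ lie in $yR$.

Let elements of $K$ act by left multiplication, and put $\theta=z\iota_1\iota_2$, an operator of degree $-1$. Since $z$ is a cycle, $\partial\theta+\theta\partial=0$. The identity $\iota_1\iota_2z=z_2\iota_1-z_1\iota_2+z\iota_1\iota_2$ gives $\theta^2=0$. So $\partial'=\partial+\theta$ is a differential. The complex $F=(K,\partial')$ has rank $2^d$ and $H_0(F)=R/(x)$.

A direct computation gives
$$\partial'e_i+e_i\partial'=\begin{cases}x_1-z\iota_2,&i=1,\\x_2+z\iota_1,&i=2,\\x_i,&i\ge3.\end{cases}$$
We claim that over the residue field of any prime $\mathfrak p\ne\mathfrak m$, one of these null-homotopic maps is invertible. This is clear if $x_i\notin\mathfrak p$ for some $i\ge3$. Otherwise $y\in\mathfrak p$, so $(z\iota_j)^2=z_j\,z\iota_j$ vanishes modulo $\mathfrak p$ for $j=1,2$. As one of $x_1,x_2$ is not in $\mathfrak p$, the claim follows. Hence $F$ is a short complex.

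In a Koszul complex, all entries of the differential lie in the annihilator of $H_0$, and this property is invariant under isomorphism. But the coefficient of $e_d$ in $\partial'(e_1e_2)$ is $\pm s\notin(x)$. So $F$ is not isomorphic to a Koszul complex. ∎

## 7. Proof of Theorem C

### The module

Let $R=k[a_1,b_1,\dots,a_n,b_n]$, with homogeneous maximal ideal $\mathfrak n$. Put
$$E=R/(a_i^2,b_i^2:1\le i\le n),\qquad\bar E=E/(\sigma).$$
The socle of $E$ is $k\sigma$, and each $\sigma/b_i$ is killed by $\mathfrak n$ in $\bar E$. So we can extend the $R$-module structure of $\bar E$ to the vector space $M=\bar E\oplus ke$ by setting
$$a_ie=\sigma/b_i,\qquad b_ie=0 .$$
The operators commute because any product of two of them kills $e$. We have $\dim_kM=4^n$ and $\mathfrak n^2e=0$.

The $R$-module $M$ is generated by $1$ and $e$, subject to the relations of $\bar E$ and those just displayed. Since $\deg(\sigma/b_i)=2n-1\ge2$, the assignment $1\mapsto e$, $e\mapsto0$ respects these relations. Let $z$ act by this endomorphism. Then $M$ is a cyclic $P$-module killed by $I$.

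We have $\sigma=a_i(zb_i)-b_i(za_i-\sigma/b_i)\in I$. So $P/I$ is spanned by $z$ and the squarefree monomials in the $a_i,b_i$ other than $\sigma$. Comparing dimensions gives $P/I\cong M$. In particular, $I$ is primary to the ideal generated by the variables, and has height $c$.

The socle of $P/I$ contains the linearly independent elements $\sigma/a_i$ and $\sigma/b_i$. So $P/I$ is not Gorenstein, and $I$ is not a complete intersection.

### Its Betti numbers

Let $W$ be the exterior algebra on $2n$ generators, with contraction operators $\iota_i,\iota_i'$ $(1\le i\le n)$. For an $R$-module $X$, the space $H(X)=\operatorname{Tor}^R(X,k)$ is the homology of $X\otimes_kW$ with differential $\sum_i(a_i\otimes\iota_i+b_i\otimes\iota_i')$.

The exact sequences $0\to\bar E\to M\to ke\to0$ and $0\to k\sigma\to E\to\bar E\to0$ have connecting maps
$$W=H(ke)\xrightarrow{\ \delta'\ }H(\bar E)\xrightarrow{\ \delta\ }H(k\sigma)=W .$$
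The map $\delta'$ sends $w$ to the class of $\sum_i(\sigma/b_i)\otimes\iota_iw$. Lifting this cycle to $E\otimes W$ and applying the differential gives $\sigma\otimes\sum_i\iota_i'\iota_iw$. So $\delta\delta'$ is the Lefschetz operator
$$u=\sum_i\iota_i'\iota_i ,$$
which also underlies the examples of [IW].

Put $N_n=\dim_k\ker u$. Then $\operatorname{rank}\delta'\ge4^n-N_n$. Also $\beta^R(\bar E)\le\beta^R(E)+\beta^R(k)=2\cdot4^n$. Hence
$$\beta^R(M)=\beta^R(\bar E)+4^n-2\operatorname{rank}\delta'\le4^n+2N_n .$$
The Koszul complex of $M$ over $P$ is the cone of $z$ acting on its Koszul complex over $R$. Therefore
$$\beta^P(P/I)\le2\beta^R(M)\le2^c+4N_n.\tag{7.1}$$

### Counting Jordan blocks

Let $J_i$ be the nilpotent Jordan block of size $i$, with $J_0=0$. On a tensor product, let the operator be the sum of the operators on the factors. Then
$$(W,u)\cong(J_2\oplus J_1\oplus J_1)^{\otimes n},$$
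and $N_n$ is its number of Jordan blocks.

The product $J_2\otimes J_i$ is multiplication by $s+t$ on $k[s,t]/(s^2,t^i)$. For $i\ge2$ its cokernel has dimension $2$, so it has two blocks. Also $(s+t)^i=i\,st^{i-1}$ and $(s+t)^{i+1}=0$. It follows that
$$J_2\otimes J_i\cong J_{i-1}\oplus J_{i+1}\ \text{ if }i\ne0\text{ in }k,\qquad J_2\otimes J_p\cong J_p\oplus J_p\ \text{ if }\operatorname{char}k=p .$$
Give $J_i$ the weight $[i]=q^{i-1}+q^{i-3}+\dots+q^{1-i}$, and extend weights additively. Note that $[2][i]=[i-1]+[i+1]$.

*Part (1).* If $\operatorname{char}k$ is $0$ or exceeds $n$, only the first rule is needed. So $W$ has weight $(2+q+q^{-1})^n=q^{-n}(1+q)^{2n}$. In each $[i]$, the coefficients of $q^0$ and $q^1$ add up to $1$. Thus
$$N_n=\binom{2n}n+\binom{2n}{n+1}=\binom{2n+1}n .$$
With (7.1) and Stirling's formula, this gives the stated bound.

When $n$ increases by one, the ratio $\binom{2n+1}n/4^n$ is multiplied by $(2n+3)/(2n+4)<1$. For $n=20$,
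$$4\binom{41}{20}=1\,076\,515\,748\,880<1\,099\,511\,627\,776=2^{40}.$$
So $4\binom cn<2^{c-1}$ for all $n\ge20$.

*Part (2).* In characteristic $p$, all blocks have size at most $p$. Set $q=\exp(\pi\sqrt{-1}/p)$, so that $[i]=\sin(i\pi/p)/\sin(\pi/p)$. Then $[p]=0$, and $[i]\ge1$ for $1\le i<p$. Under both rules, tensoring with $J_2$ multiplies the weight by $[2]=2\cos(\pi/p)$.

So $W$ has at most $(2+2\cos(\pi/p))^n$ blocks of size less than $p$. It has at most $4^n/p$ blocks of size $p$. Hence $\limsup N_n/4^n\le1/p$, and (7.1) gives the assertion. ∎

**Remark.** The flat substitution $z\mapsto z^{2n-2}$ makes $I$ homogeneous in the standard grading and preserves its Betti numbers. Adjoining a new variable to both $P$ and $I$ raises the height by one and doubles $\beta$. So in characteristic $0$ there are homogeneous binomial ideals violating the Charalambous–Evans–Miller bound in every height $c\ge41$.
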